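\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\rot}{\operatorname{rot}}

\begin{document}

\title[Infinitely many homotopic harmonic maps]{Infinitely many homotopic solutions to the Dirichlet problem for harmonic maps on the disc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary 58E20; Secondary 35J57, 53C43}
\keywords{Harmonic maps, Dirichlet problem, Non-minimizing solutions, Bubbles}

\begin{abstract}
We study the multiplicity of solutions $u:D\to\Sp$ to the problem
\begin{equation*}
\left\{\begin{array}{rll}
-\Delta u&=|\nabla u|^2u, &\hbox{ in }D,\\
u&=g, &\hbox{ on }\partial D,
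\end{array}\right.\tag{$P$}
\end{equation*}
where $D$ is the unit disc. For a generic smooth datum $g$, we prove that every homotopy class of extensions of $g$, with at most one exception, contains infinitely many solutions to $(P)$, with unbounded energy. For a generic embedding $g$ there is no exception. The solutions come from rational maps with many triple points, by attaching a bubble of the opposite orientation at each of these points.
\end{abstract}

\maketitle

\section{Introduction}

We are concerned with the number of solutions to the Dirichlet problem for harmonic maps:
\begin{equation}\label{main}
\left\{\begin{array}{rll}
-\Delta u&=|\nabla u|^2u, &\hbox{ in }D,\\
u&=g, &\hbox{ on }\partial D,
\end{array}\right.
\end{equation}
where $D:=\{z\in\C:|z|<1\}$, $u$ takes values in the unit sphere $\Sp\subset\R^3$ and $g\in C^\infty(\partial D,\Sp)$. The solutions are the critical points of the energy
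$$E(u):=\frac12\int_D|\nabla u|^2 .$$
The extensions of $g$ fall into infinitely many homotopy classes relative to $\partial D$, which are distinguished by the degree.

\medskip

The answer depends strongly on $g$. When $g$ is constant, Lemaire \cite{le} proved that the only solution is the constant one. When $g$ is not constant, Brezis and Coron \cite{bc} and Jost \cite{jo} found two solutions, which minimize $E$ in two different classes. Soyeur \cite{so}, Qing \cite{qi} and Kuwert \cite{ku} then determined the classes in which the infimum of $E$ is attained. In particular, every class contains a minimizer if $g$ has neither a holomorphic nor an antiholomorphic extension. On the other hand, if $g$ is the standard parametrization of a circle, only two classes contain a minimizer \cite{bc}, and Brezis \cite[Section 3]{br} asked whether this datum admits any further solution.

Much less is known about solutions which do not minimize in their class. The Palais--Smale condition fails because of bubbling, and Morse theory has been applied in ranges of energy where bubbling can be excluded, see Chang \cite{ch}. To our knowledge, it has not been decided whether the energy of the solutions to \eqref{main} in a fixed homotopy class must be bounded, and no datum was known for which it is not.

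\medskip

We show here that unboundedness is the typical behavior. We need some notation. We identify $\Sp$ with $\C\cup\{\infty\}$, so that $T\Sp$ is a Hermitian line bundle. The immersions form an open and dense subset $\mathcal I$ of the Baire space $C^\infty(\partial D,\Sp)$. Given $g\in\mathcal I$ and a continuous extension $u$ of $g$, we trivialize $u^*T\Sp$ over $\overline D$ and we set
$$\iota(u):=\hbox{the winding number of $\partial_\theta g$ along $\partial D$ in this trivialization.}$$
After a rotation, $g$ omits $\infty$ and is a plane curve, with rotation number $\rot(g)$. The coordinate vector field of $\C$ has a zero of index $2$ at $\infty$, and therefore
\begin{equation}\label{iota}
\iota(u)=2\deg(u,D,\infty)+\rot(g).
\end{equation}
Thus $\iota$ is a bijection from the set of homotopy classes of extensions of $g$ onto the set of integers with the parity of $\rot(g)$. We call these integers \emph{admissible for $g$}. The parity is locally constant in $\mathcal I$, and it is odd if $g$ is an embedding.

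A solution $u$ is \emph{non-degenerate} if its Jacobi operator
\begin{equation}\label{jacobi}
J_u\xi:=-(\Delta\xi)^\top-|\nabla u|^2\xi,\qquad \xi\cdot u=0,
\end{equation}
has trivial kernel under the condition $\xi=0$ on $\partial D$. Here $\top$ denotes the projection onto $T_u\Sp$. Finally, the Hopf differential of $u$ is given by the holomorphic function
$$\varphi_u:=|u_x|^2-|u_y|^2-2i\,u_x\cdot u_y .$$

Our result reads as follows.

\begin{theorem}\label{thm}
There is a dense $G_\delta$ subset $\mathcal R$ of $C^\infty(\partial D,\Sp)$, contained in $\mathcal I$, with the following property. For any $g\in\mathcal R$ and any admissible integer $m\neq0$, problem \eqref{main} has a sequence of solutions $u_n\in C^\infty(\overline D,\Sp)$ such that
\begin{itemize}
\item[(i)] $\iota(u_n)=m$ and $u_n$ is non-degenerate for every $n$,
\item[(ii)] $E(u_n)\to+\infty$,
\item[(iii)] $\varphi_{u_n}\to0$ uniformly in $\overline D$.
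\end{itemize}
In particular, if $g\in\mathcal R$ is an embedding, every homotopy class contains infinitely many solutions.
\end{theorem}

So problem \eqref{main} has no energy bound in terms of the datum and of the degree, in any open set of data. The restriction $m\ne0$ is necessary for (iii), see Proposition \ref{sharp}. We do not know whether the class $\iota=0$, when it exists, generically contains a sequence satisfying only (ii). Some restriction on $g$ is also needed, by Lemaire's theorem. The theorem says nothing about an individual datum such as the circle, but it applies to arbitrarily small smooth perturbations of any datum.

\medskip

The proof rests on an approximation of $g$ by the boundary values of a rational map $f$ with large energy and with
$$f'=z^{m-1}s^2 .$$
If $s$ has $k$ simple zeros in $D$, then $\iota(f)=m+2k$. We return to the class $m$ by attaching a bubble of degree $-1$ at each of these $k$ points, at the cost of a small change of the boundary values. This is done exactly, through the Weierstrass representation of Dorfmeister, Pedit and Wu \cite{dpw}. The fact that suitable poles of the potential give smooth maps goes back to Dorfmeister and Haak \cite{dh}; we verify directly the case that we need. The control of the critical points of $f$ through the periods of its derivative is in the spirit of Gunning and Narasimhan \cite{gn}, and the homotopy class is computed by counting the zeros of $\partial u$, as in Eells and Wood \cite{ew}. A slight change of the radius of the disc makes the resulting map non-degenerate. It then persists for an open set of data, and Baire's theorem concludes the proof.

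\medskip

Section \ref{s2} contains the construction of the rational maps and of the harmonic maps with $k$ bubbles. Theorem \ref{thm} is proved in Section \ref{s3}, where we also discuss the class $\iota=0$. The non-degeneracy for most radii is proved in Appendix A.

\section{Construction of the bubbling maps}\label{s2}

For a smooth map $u$ into $\Sp$ we write $du=\partial u\,dz+\bar\partial u\,d\bar z$, where $\partial u$ and $\bar\partial u$ are sections of the complex line bundle $u^*T\Sp$. We recall from \cite{ew} that $u$ is harmonic if and only if $\nabla_{\bar z}\partial u=0$, that is, $\partial u$ is a holomorphic section. Moreover,
\begin{equation}\label{basic}
|\varphi_u|=4|\partial u|\,|\bar\partial u|,\qquad \partial_\theta u=i\,(z\,\partial u-\bar z\,\bar\partial u).
\end{equation}

\begin{lemma}\label{count}
Let $u\in C^\infty(\overline D,\Sp)$ be harmonic, with $|\partial u|>|\bar\partial u|$ on $\partial D$. Then $u|_{\partial D}\in\mathcal I$ and $\iota(u)=1+Z$, where $Z\ge0$ is the number of zeros of $\partial u$ in $D$, counted with multiplicity.
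\end{lemma}

\begin{proof}
By \eqref{basic}, on $\partial D$ the section $\partial_\theta u$ is homotopic to $iz\,\partial u$ through nowhere vanishing sections. The winding number of $iz\,\partial u$ is $1+Z$.
\end{proof}

We first build the rational maps.

\begin{lemma}\label{rational}
Let $g\in\mathcal I$, let $m\ge1$ be admissible for $g$, let $\mathcal V$ be an open neighborhood of $g$ in $C^\infty(\partial D,\Sp)$ and let $K>0$. There exist rational functions $f$ and $s$ and a rotation $T$ of $\Sp$ such that
\begin{itemize}
\item[(a)] $f'=z^{m-1}s^2$,
\item[(b)] all the zeros and poles of $s$ in $\C$ are simple, and none of them lies in $\{0\}\cup\partial D$,
\item[(c)] $T^{-1}\circ f|_{\partial D}\in\mathcal V$ and $E(f)>K$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $\mathcal V\subset\mathcal I$ and, after a rotation, that $g$ omits $\infty$. Truncating the Fourier series, we may also assume that $g$ is the restriction of a Laurent polynomial. Since $\partial_\theta g=izg'$, the function $z^{1-m}g'$ does not vanish on $\partial D$ and its winding number is $\rot(g)-m$, which is even. Hence
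$$g'=z^{m-1}\sigma^2,\qquad \sigma=\sum_{l\in\mathbb Z}c_lz^l,$$
where $\sigma$ is holomorphic and nowhere zero in an annulus around $\partial D$. Fix $j\in\mathbb Z$ such that $\int_{\partial D}z^{m-1+j}\sigma\,dz\neq0$ and set
$$\sigma_n:=\sum_{|l|\le n}c_lz^l+n^{-n}z^{-n-1}.$$
Then $\sigma_n\to\sigma$ uniformly near $\partial D$. The function
$$t\mapsto\int_{\partial D}z^{m-1}(\sigma_n+tz^j)^2\,dz$$
is a polynomial of degree at most two. As $n\to\infty$ its constant term tends to $\int_{\partial D}g'\,dz=0$, the coefficient of $t$ has a non-zero limit, and the coefficient of $t^2$ is fixed. So for large $n$ it has a root $t_n$, with $t_n\to0$.

Put $s_n:=\sigma_n+t_nz^j$. The Laurent polynomial $z^{m-1}s_n^2$ has no residue. Its primitive $f_n$, normalized by $f_n(1)=g(1)$, is a Laurent polynomial, and $f_n\to g$ in $C^\infty(\partial D)$. For $n\ge\max(m,|j|)$, the functions $s_n$ and $f_n$ have poles at $0$ of orders $n+1$ and $2n+2-m$ respectively. Take $R>\max|g|$. By the argument principle, for large $n$ every $w$ with $|w|>R$ has $2n+2-m$ preimages in $D$ under $f_n$. The energy of a holomorphic map is its area counted with multiplicity, so
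$$E(f_n)\ge(2n+2-m)\operatorname{Area}_{\Sp}\{|w|>R\}.$$
We fix such an $n$, so large that $f_n|_{\partial D}\in\mathcal V$ and $E(f_n)>K$.

It remains to achieve (b). Let $c\in\C\setminus f_n(\partial D)$ be a regular value of $f_n$ and consider the rotation
$$T(w):=\frac{\bar c\,w+1}{c-w}.$$
We have
$$(T\circ f_n)'=z^{m-1}\tilde s^{\,2},\qquad \tilde s:=\sqrt{1+|c|^2}\,\frac{s_n}{c-f_n}.$$
The rational function $\tilde s$ vanishes at $0$ to the order $n+1-m\ge1$. Its poles in $\C$ are simple, and it has no zeros or poles on $\partial D$. Let $p$ be the monic polynomial whose roots are the poles of $\tilde s$ in $\C$, each taken once. Then $p\tilde s$ is a polynomial. For $\delta\neq0$ we define
$$s:=\tilde s+\delta p,\qquad f(z):=T(f_n(z))+\int_0^z\zeta^{m-1}\bigl(2\delta\,p\tilde s+\delta^2p^2\bigr)(\zeta)\,d\zeta .$$
Then (a) holds, $s$ has the same simple poles in $\C$ as $\tilde s$, and $s(0)=\delta p(0)\ne0$. The zeros of $s$ in $\C$ are the solutions of $\tilde s/p=-\delta$. As $\tilde s/p$ is not constant, they are simple for all but finitely many $\delta$. When $\delta\to0$, we have $s\to\tilde s$ and $f\to T\circ f_n$ smoothly on compact sets which avoid the roots of $p$, and Fatou's lemma gives $\liminf E(f)\ge E(f_n)$. Therefore (b) and (c) hold for all small $\delta\ne0$.
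\end{proof}

Next, we recall the representation of harmonic maps by loops. Let $\Lambda$ be the Banach Lie group of the maps $\Phi:\{|\lambda|=1\}\to SL_2(\C)$ of class $H^1$ whose diagonal entries are even in $\lambda$ and whose off-diagonal entries are odd. We use three subgroups:
\begin{itemize}
\item $\Lambda_u$, the loops with values in $SU(2)$;
\item $\Lambda^+$, the loops which extend holomorphically to $|\lambda|<1$ (their value at $\lambda=0$ is diagonal);
\item $\Lambda^+_*$, the loops in $\Lambda^+$ whose value at $\lambda=0$ has positive diagonal entries.
\end{itemize}
The Iwasawa decomposition (\cite[Chapter 8]{ps}, and \cite[Section 2]{dpw} in this form) states that
\begin{equation}\label{iwa}
\hbox{\emph{the product $\Lambda_u\times\Lambda^+_*\to\Lambda$, $(F,B)\mapsto FB$, is a diffeomorphism.}}
\end{equation}
For $\Phi=FB$, let $\pi(\Phi)\in\C P^1=\Sp$ be the line spanned by the second column of $F$ at $\lambda=1$, namely
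$$\pi(\Phi):=F_{12}(1)/F_{22}(1).$$
The map $\pi$ is smooth. If $G\in\Lambda^+$, then $BG$ is the product of a constant diagonal unitary matrix and an element of $\Lambda^+_*$. Hence
\begin{equation}\label{inv}
\pi(\Phi G)=\pi(\Phi)\quad\hbox{for any }G\in\Lambda^+ .
\end{equation}

The next lemma is a special case of the construction in \cite{dpw}. We include the proof because we need the formula for $\partial u$.

\begin{lemma}\label{loop}
Let $U\subset\C$ be open, let $a,b$ be holomorphic in $U$ and let $\Phi:U\to\Lambda$ satisfy
$$\Phi^{-1}d\Phi=\lambda^{-1}\begin{pmatrix}0&a\\ b&0\end{pmatrix}dz .$$
Then $u:=\pi(\Phi)$ is a smooth harmonic map, $\partial u$ has the same zeros as $a$ with the same multiplicities, and $|\varphi_u|=16|ab|$.
\end{lemma}

\begin{proof}
Write $\Phi=FB$ as in \eqref{iwa}, with $B|_{\lambda=0}=\operatorname{diag}(\rho,\rho^{-1})$ and $\rho>0$. The form
$$\alpha:=F^{-1}dF=B(\Phi^{-1}d\Phi)B^{-1}-dB\,B^{-1}$$
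contains no power of $\lambda$ below $\lambda^{-1}$, and it is skew-Hermitian for $|\lambda|=1$. Therefore
$$\alpha=\lambda^{-1}A\,dz+\begin{pmatrix}i\omega&0\\0&-i\omega\end{pmatrix}-\lambda A^*d\bar z,\qquad A=\begin{pmatrix}0&\rho^2a\\ \rho^{-2}b&0\end{pmatrix},$$
for a real $1$-form $\omega$. The coefficient of $\lambda^{-1}$ in the equation $d\alpha+\alpha\wedge\alpha=0$ gives
\begin{equation}\label{mc}
d(\rho^2a\,dz)+2i\omega\wedge\rho^2a\,dz=0 .
\end{equation}
Let $F_1,F_2$ be the columns of $F$ at $\lambda=1$. The tangent space of $\C P^1$ at $u=\C F_2$ is $\operatorname{Hom}(\C F_2,\C F_1)$. It is spanned by $e:F_2\mapsto F_1$, which has length $2$ for the metric of the unit sphere. From $dF=F\alpha$ we get $\nabla e=(\alpha_{11}-\alpha_{22})e=2i\omega\,e$ and $du=\alpha_{12}\,e$. Thus
$$\partial u=\rho^2a\,e,\qquad \bar\partial u=-\rho^{-2}\bar b\,e .$$
Now \eqref{mc} means that $\nabla_{\bar z}\partial u=0$, so $u$ is harmonic. The other claims follow from the last two formulas and \eqref{basic}.
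\end{proof}

We can now attach the bubbles.

\begin{proposition}\label{bubbles}
Let $f$ and $s$ satisfy (a) and (b) of Lemma \ref{rational}, and let $S$ be the finite set of the zeros and poles of $s$ in $\C$. There exist smooth harmonic maps $u_\varepsilon:\C\to\Sp$, $\varepsilon>0$, such that
\begin{itemize}
\item[(i)] $u_\varepsilon\to f$ in $C^\infty_{loc}(\C\setminus S)$ as $\varepsilon\to0$,
\item[(ii)] $\partial u_\varepsilon$ has order $m-1$ at $0$ and does not vanish in $\C\setminus\{0\}$,
\item[(iii)] $|\varphi_{u_\varepsilon}|\le C\varepsilon$ in $\overline D$, with $C$ independent of $\varepsilon$.
\end{itemize}
\end{proposition}

\begin{proof}
Denote by $x_j$ the zeros and by $y_l$ the poles of $s$ in $\C$. By (a) and (b), the poles of $f$ in $\C$ are the points $y_l$ and they are simple, while $f'$ has a zero of order exactly two at each $x_j$. By Hermite interpolation there is a polynomial $q$ such that
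$$h(z):=\sum_j\frac1{z-x_j}+q(z)\quad\hbox{satisfies}\quad h'(y_l)=h''(y_l)=0\ \hbox{ for every }l .$$
The rational function $f'h'$ has no poles in $\C$, so it is a polynomial. In $\C\setminus S$ we consider the linear equation
\begin{equation}\label{ode}
d\Phi=\Phi\,\eta_\varepsilon,\qquad \eta_\varepsilon:=\lambda^{-1}\begin{pmatrix}0&df\\ \varepsilon\,dh&0\end{pmatrix},\qquad \Phi|_{z=1}=\begin{pmatrix}1&\lambda^{-1}f(1)\\0&1\end{pmatrix}.
\end{equation}
Its solution $\Phi_\varepsilon$ takes values in $\Lambda$ and is, a priori, multivalued.

\smallskip
\emph{Step 1. The poles of $\eta_\varepsilon$ can be gauged away.} Near $y_l$ we use the coordinate $\zeta=-1/f$. Then $df=\zeta^{-2}d\zeta$ and, by the choice of $h$, $\varepsilon\,dh=\zeta^2\beta\,d\zeta$ with $\beta$ holomorphic. For $\zeta\neq0$ let
$$G:=\begin{pmatrix}\zeta^{-1}&0\\ \lambda&\zeta\end{pmatrix}\in\Lambda^+,\qquad G^{-1}=\begin{pmatrix}\zeta&0\\ -\lambda&\zeta^{-1}\end{pmatrix}.$$
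We compute
$$\eta_\varepsilon G+dG=\begin{pmatrix}0&\lambda^{-1}\zeta^{-1}\\ \lambda^{-1}\zeta\beta&1\end{pmatrix}d\zeta,$$
and so
\begin{equation}\label{g1}
G^{-1}\eta_\varepsilon G+G^{-1}dG=\lambda^{-1}\begin{pmatrix}0&1\\ \beta&0\end{pmatrix}d\zeta .
\end{equation}
Near $x_j$ we use the coordinate $\zeta=-1/(\varepsilon h)$. Then $\varepsilon\,dh=\zeta^{-2}d\zeta$ and $df=\zeta^2\gamma\,d\zeta$, with $\gamma$ holomorphic and $\gamma(0)\ne0$. The same computation, with the two basis vectors exchanged, gives
\begin{equation}\label{g2}
G^{-1}\eta_\varepsilon G+G^{-1}dG=\lambda^{-1}\begin{pmatrix}0&\gamma\\ 1&0\end{pmatrix}d\zeta,\qquad G:=\begin{pmatrix}\zeta&\lambda\\0&\zeta^{-1}\end{pmatrix}\in\Lambda^+ .
\end{equation}

\smallskip
\emph{Step 2. Definition of $u_\varepsilon$.} The right-hand sides of \eqref{g1} and \eqref{g2} are holomorphic at $\zeta=0$. Hence, near a point of $S$ and for any branch of $\Phi_\varepsilon$, the product $\Psi:=\Phi_\varepsilon G$ solves a linear equation with holomorphic coefficients. It therefore extends to a holomorphic map from a full neighborhood of that point into $\Lambda$. Since $G$ is single valued, no branch of $\Phi_\varepsilon$ has monodromy around a point of $S$. Loops around these points generate $\pi_1(\C\setminus S)$, so $\Phi_\varepsilon$ is single valued.

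We set $u_\varepsilon:=\pi(\Phi_\varepsilon)$ in $\C\setminus S$. By \eqref{inv}, $u_\varepsilon=\pi(\Psi)$ near each point of $S$. Lemma \ref{loop}, applied to $\Phi_\varepsilon$ and to the maps $\Psi$, shows that $u_\varepsilon$ extends to a smooth harmonic map on $\C$.

\smallskip
\emph{Step 3. Proof of (i)--(iii).} By Lemma \ref{loop}, \eqref{g1} and \eqref{g2}, $\partial u_\varepsilon$ does not vanish on $S$. In $\C\setminus S$ it has the same zeros as $f'=z^{m-1}s^2$. This proves (ii). The same lemma gives $|\varphi_{u_\varepsilon}|=16\varepsilon|f'h'|$ in $\C\setminus S$, hence in $\C$ by continuity. This proves (iii).

For $\varepsilon=0$ the solution of \eqref{ode} and its decomposition \eqref{iwa} are
$$\Phi_0=\begin{pmatrix}1&\lambda^{-1}f\\0&1\end{pmatrix}
=\frac1{\sqrt{1+|f|^2}}\begin{pmatrix}1&\lambda^{-1}f\\-\lambda\bar f&1\end{pmatrix}\cdot\frac1{\sqrt{1+|f|^2}}\begin{pmatrix}1&0\\ \lambda\bar f&1+|f|^2\end{pmatrix}.$$
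Thus $\pi(\Phi_0)=f$. By continuous dependence in \eqref{ode}, $\Phi_\varepsilon\to\Phi_0$ locally uniformly in $\C\setminus S$, and the derivatives converge as well because these maps are holomorphic. As $\pi$ is smooth, (i) follows.
\end{proof}

Near $x_j$ the section $\partial f$ has a double zero, whereas $\partial u_\varepsilon$ has none. So, in a small disc around $x_j$, the map $u_\varepsilon$ has degree $-1$ relative to $f$. These are the bubbles mentioned in the Introduction.

\section{Proof of the main theorem}\label{s3}

For an integer $m$, let $\mathcal I_m$ be the open set of the $g\in\mathcal I$ for which $m$ is admissible. It depends only on the parity of $m$. For $n\ge1$, let $\mathcal U_{m,n}$ be the set of the $g\in\mathcal I_m$ for which \eqref{main} has a non-degenerate solution $u\in C^\infty(\overline D,\Sp)$ with
\begin{equation}\label{cond}
\iota(u)=m,\qquad E(u)>n,\qquad \max_{\overline D}|\varphi_u|<\frac1n .
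\end{equation}
Conditions \eqref{cond} are stable under small perturbations of $u$ in $C^1(\overline D)$.

\begin{proposition}\label{opendense}
Let $m\neq0$ and $n\ge1$. Then
\begin{itemize}
\item[(i)] $\mathcal U_{m,n}$ is open,
\item[(ii)] $\mathcal U_{m,n}$ is dense in $\mathcal I_m$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Let $g\in\mathcal U_{m,n}$, with solution $u$, and fix $\nu\in(0,1)$. Any datum close to $g$ has the form $\exp_g v$, where $v$ is a small section of $g^*T\Sp$. We extend $v$ to a section $V$ of $u^*T\Sp$ by a bounded linear operator in $C^{2,\nu}$. We look for a solution
$$\tilde u=\exp_u(V+\xi),\qquad \xi\in C^{2,\nu}(\overline D,u^*T\Sp),\quad \xi|_{\partial D}=0 .$$
The vector $\Delta\tilde u+|\nabla\tilde u|^2\tilde u$ lies in $T_{\tilde u}\Sp$. When $\tilde u$ is close to $u$, it vanishes if and only if its projection onto $T_u\Sp$ does. This projection is a smooth function of $(v,\xi)$ with values in $C^{0,\nu}(\overline D,u^*T\Sp)$. Its derivative in $\xi$ at $(0,0)$ is $-J_u$, which is an isomorphism by non-degeneracy and the Fredholm alternative.

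The implicit function theorem gives a solution $\tilde u$ for each small $v$, and $\tilde u\to u$ in $C^{2,\nu}$ as $v\to0$. For smooth data, $\tilde u$ is smooth up to the boundary by Schauder theory. Invertibility of the Jacobi operator and \eqref{cond} are open conditions, and (i) follows.

\smallskip
(ii) Composition with a reflection of $\Sp$ changes the sign of $\iota$, and it preserves the equation, the energy, the Hopf differential and non-degeneracy. So we may assume that $m\ge1$.

Let $g\in\mathcal I_m$ and let $\mathcal V\subset\mathcal I_m$ be an open neighborhood of $g$. Take $f,s,T$ from Lemma \ref{rational} with $K=n$, and $u_\varepsilon$ from Proposition \ref{bubbles}. Since $S\cap\partial D=\emptyset$, the maps $u_\varepsilon$ converge smoothly to $f$ near $\partial D$. There $\bar\partial f=0$ and $\partial f\ne0$. Hence, for small $\varepsilon$,
$$T^{-1}\circ u_\varepsilon|_{\partial D}\in\mathcal V\qquad\hbox{and}\qquad|\partial u_\varepsilon|>|\bar\partial u_\varepsilon|\ \hbox{ on }\partial D .$$
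By Lemma \ref{count} and Proposition \ref{bubbles} (ii),
$$\iota(u_\varepsilon)=1+(m-1)=m .$$
Fatou's lemma gives $\liminf_{\varepsilon\to0}E(u_\varepsilon)\ge E(f)>n$, and $\varphi_{u_\varepsilon}\to0$ uniformly in $\overline D$. We can thus fix $\varepsilon$ so that the harmonic map $w:=T^{-1}\circ u_\varepsilon$ satisfies \eqref{cond} and $w|_{\partial D}\in\mathcal V$.

The maps $w_r(z):=w(rz)$ are harmonic, and they converge to $w$ in $C^\infty(\overline D)$ as $r\uparrow1$. By Proposition \ref{nondeg}, $w_r$ is non-degenerate for all $r<1$ close to $1$. Therefore $w_r|_{\partial D}\in\mathcal U_{m,n}\cap\mathcal V$ for $r<1$ close enough to $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
We define
$$\mathcal R:=\Bigl(\bigcap_{m\ {\rm odd}}\ \bigcap_{n\ge1}\mathcal U_{m,n}\Bigr)\cup\Bigl(\bigcap_{m\ {\rm even},\,m\ne0}\ \bigcap_{n\ge1}\mathcal U_{m,n}\Bigr).$$
By Proposition \ref{opendense} and Baire's theorem, the two sets in parentheses are dense $G_\delta$ subsets of $\mathcal I_1$ and of $\mathcal I_0$ respectively. The disjoint union $\mathcal I_0\cup\mathcal I_1=\mathcal I$ is open and dense, so $\mathcal R$ is a dense $G_\delta$ subset of $C^\infty(\partial D,\Sp)$.

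If $g\in\mathcal R$ and $m\neq0$ is admissible, then $g\in\mathcal U_{m,n}$ for every $n$. The corresponding solutions $u_n$ satisfy (i)--(iii) by \eqref{cond}. If $g$ is an embedding, then $\rot(g)=\pm1$, so by \eqref{iota} no class has $\iota=0$.
\end{proof}

We end by showing that (iii) cannot hold in the class $\iota=0$.

\begin{proposition}\label{sharp}
Let $g\in\mathcal I$ and let $u\in C^\infty(\overline D,\Sp)$ solve \eqref{main} with $\iota(u)=0$. Then
$$\max_{\partial D}|\varphi_u|\ge\min_{\partial D}|\partial_\theta g|^2>0 .$$
\end{proposition}

\begin{proof}
If $|\partial u|>|\bar\partial u|$ on all of $\partial D$, then $\iota(u)\ge1$ by Lemma \ref{count}. If the opposite inequality holds on all of $\partial D$, a reflection gives $\iota(u)\le-1$. So $|\partial u|=|\bar\partial u|$ at some point of $\partial D$. At that point \eqref{basic} yields $|\partial_\theta g|^2\le4|\partial u|^2=|\varphi_u|$.
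\end{proof}

\appendix

\section{Non-degeneracy for most radii}

The argument below is the one behind the Morse index theorem of Smale \cite{sm}.

\begin{proposition}\label{nondeg}
Let $w\in C^\infty(\overline D,\Sp)$ be harmonic. Then $w_r(z):=w(rz)$ is non-degenerate for all but finitely many $r\in(0,1]$.
\end{proposition}

\begin{proof}
\begin{itemize}
\item[(i)] Let $\mu_1(r)\le\mu_2(r)\le\dots$ be the Dirichlet eigenvalues of the operator $J_w$ of \eqref{jacobi} in $D_r:=\{|z|<r\}$. By scaling, $w_r$ is degenerate if and only if $\mu_k(r)=0$ for some $k$. By the min-max principle, each $\mu_k$ is non-increasing in $r$.

\item[(ii)] We claim that each $\mu_k$ is strictly decreasing. Suppose that $\mu_k(r)=\mu_k(r')$ with $r<r'$, and extend by zero the first $k$ eigensections of $D_r$. Their span contains a section $\xi\ne0$ which is $L^2$-orthogonal to the first $k-1$ eigensections of $D_{r'}$. Its Rayleigh quotient is at most $\mu_k(r')$, so $\xi$ is an eigensection in $D_{r'}$.

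In an orthonormal frame of $w^*T\Sp$, the eigenvalue equation gives $|\Delta\xi|\le C(|\xi|+|\nabla\xi|)$. By Aronszajn's theorem \cite{ar}, a solution of this inequality in a connected domain vanishes identically if it vanishes in an open subset. Since $\xi=0$ in $D_{r'}\setminus\overline{D_r}$, we reach a contradiction.

\item[(iii)] There is $k_0$ such that $\mu_k(1)>0$ for $k>k_0$, and then $\mu_k>0$ in $(0,1]$ for these $k$. By (ii), each of $\mu_1,\dots,\mu_{k_0}$ vanishes at most once. \qedhere
\end{itemize}
\end{proof}

\end{document}
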